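\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{con}[thm]{Construction}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\K}{\mathrm{K}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\type}{type}

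\begin{document}

\title{Koszul Duality and Descent in Linkage Classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We use the top Koszul homology module to study linkage over Gorenstein local rings. Linking a zero-dimensional ideal by a minimal reduction lowers its multiplicity, unless that multiplicity is already the least one in the linkage class. This has two consequences for Cohen-Macaulay ideals of arbitrary height. The first is a terminating test for membership in the linkage class of a complete intersection; the second is the local Lazarsfeld-Rao property.
\end{abstract}

\maketitle

\section*{Introduction}

Let $(R,\m)$ be a Gorenstein local ring with infinite residue field and $I$ be a Cohen-Macaulay ideal of height $g\geq 1$. A \emph{link} of $I$ is an ideal $\fa:I$, where $\fa\subseteq I$ is generated by a regular sequence of length $g$. The ideals reached from $I$ by finitely many links form its \emph{linkage class}, and those reached by an even number of links form its \emph{even class}. The ideal $I$ is \emph{licci} if its linkage class contains a complete intersection. We ask whether one can always descend to the simplest members of a class, and how one recognizes that the descent is over.

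In codimension two this is well understood. Cohen-Macaulay ideals of height two in a regular local ring are licci \cite{PS}, and even classes of codimension two subschemes have the \emph{Lazarsfeld-Rao property} \cite{LR,MP,BBM,Ha}: every member descends to a minimal one by double links of a special kind, and the minimal members are deformations of one another. Whether classes of higher codimension have such a structure is a long-standing question; see \cite{BM,MN}. Even for licci ideals the obvious strategy fails. Huneke, Migliore, Nagel and Ulrich \cite{HMNU} found homogeneous licci ideals of height three that never reach a complete intersection if one always links by forms of the smallest possible degrees.

We answer these questions in the local setting. We use a standard isomorphism that also appears in the duality for Koszul homology studied by Herzog \cite{He} and by Miller, Rahmati and Striuli \cite{MRS}. If $I$ has $n$ generators, the self-duality of the Koszul complex identifies $\HH_{n-g}$ with the dualizing module $(\fa:I)/\fa$, for every choice of $\fa$. In Section 1 we use this to carry information from one link of $I$ to the top Koszul cycles, and from there to all other links. In Section 2 we pass from links to chains of links and obtain the following; see Theorems~\ref{thm:chain} and \ref{thm:minimal}. A bar denotes integral closure and $e(-)$ denotes Hilbert-Samuel multiplicity.

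\vspace{1mm}

\noindent{\bf Theorem A.}
{\em Let $I$ be an $\m$-primary ideal and $J$ be any minimal reduction of $I$. Then either $e(J:I)<e(I)$, or every ideal in the linkage class of $I$ is contained in $\ov I$.}

\vspace{1mm}

The closest earlier result that we know is due to Polini and Ulrich \cite{PU}, who use the first universal link to detect ideals that contain their whole linkage class. Replacing $I$ by $\ov I$ turns that special situation into one half of a dichotomy.

Theorem A yields a test for the licci property; see Corollary~\ref{cor:test}. We write $\deg(R/I)$ for the multiplicity of the local ring $R/I$.

\vspace{1mm}

\noindent{\bf Theorem B.}
{\em Let $I$ be a Cohen-Macaulay ideal. Fix a general Artinian reduction of $R/I$ and link repeatedly, each time by a regular sequence that lifts a minimal reduction. Whatever choices are made, $I$ is licci if and only if a complete intersection appears after fewer than $2\deg(R/I)$ links.}

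\vspace{1mm}

In particular, the licci property is decidable. Huneke and Ulrich \cite{HU1,HU2} proved that $I$ is licci precisely when one of its iterated universal links is a complete intersection, but that criterion does not say when to stop looking. They gave an obstruction in terms of graded Betti numbers in \cite{HU1}, and an algorithm for monomial ideals of finite colength in \cite{HU3}. Further numerical restrictions on licci ideals appear in recent work of Huneke, Polini and Ulrich \cite{HPU1,HPU2}. In characteristic zero, Guerrieri, Ni and Weyman \cite{GNW} describe the non-licci locus of a perfect ideal of height three by means of Kac-Moody representations. As far as we know, neither a terminating test nor a bound on the number of links in terms of the multiplicity was available for arbitrary Cohen-Macaulay ideals.

In Section 3 we describe the zero-dimensional ideals at which the descent stops. Their integral closure is an invariant of the linkage class. In Section 4 we prove the Lazarsfeld-Rao property; see Theorem~\ref{thm:LR}. An \emph{elementary biliaison} is a double link whose two regular sequences share $g-1$ elements.

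\vspace{1mm}

\noindent{\bf Theorem C.}
{\em Let $I$ be a Cohen-Macaulay ideal.
\begin{itemize}
\item[(a)] If $\deg(R/I)$ is not the least multiplicity in the even class of $I$, then a single elementary biliaison lowers it.
\item[(b)] If $I$ is not licci, then the ideals of least multiplicity in its even class also have the least number of generators and the least type. Any two of them are fibers of a one-parameter family of constant multiplicity.
\end{itemize}}

\vspace{1mm}

These results hold in every height and every characteristic. They are local statements: our links need not be homogeneous when $I$ is, and we do not settle the graded form of the Lazarsfeld-Rao problem.

The following conventions are in force throughout. Length is denoted by $\lambda$ and the minimal number of generators by $\mu$. We admit the unit ideal as a member of a linkage class, with multiplicity and colength zero. It is a link of every complete intersection, and of no other ideal. A complete intersection $(f_1,\dots,f_g)$ is linked to itself by $(f_1,\dots,f_{g-1},f_g^2)$. Hence an ideal is licci if and only if its linkage class, equivalently its even class, contains $R$.

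We need two facts on integral closure. The first is due to Itoh \cite[Theorem~1]{It} and, for Cohen-Macaulay rings containing a field, to Huneke \cite{Hu}. The second is due to Rees \cite{Re}.

\vspace{2mm}

\noindent{\bf Fact 1.}
{\em If $J$ is generated by a regular sequence in a noetherian ring, then $J\cap\ov{J^2}=J\,\ov J$.}

\vspace{2mm}

\noindent{\bf Fact 2.}
{\em If $J\subseteq L$ are ideals primary to the maximal ideal of a Cohen-Macaulay local ring, then $e(L)\leq e(J)$, with equality if and only if $L\subseteq\ov J$.}

\section{Koszul duality and direct links}

In this section we show that one link, taken by a reduction, decides whether all the links of an ideal are integral over it. Here $R$ may be any noetherian local ring.

\begin{con}\label{con:koszul}
Let $\by=y_1,\dots,y_n$ generate a proper ideal $I$ of grade $g\geq1$. Let $\K^\bullet(\by)$ be the exterior algebra on a basis $\epsilon_1,\dots,\epsilon_n$, with differential given by multiplication by $\sum y_i\epsilon_i$. It is isomorphic to the Koszul complex $\K_{n-\bullet}(\by)$, by a map that permutes the standard bases up to sign. For every regular sequence $\ba$ of length $g$ in $I$ one has
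\[
\HH_{n-g}(\by)\cong\HH^g(\by)\cong\Ext^g_R(R/I,R)\cong((\ba):I)/(\ba);
\]
see \cite[Section~1]{MRS}. The first module does not depend on $\ba$.

Write an element of $\K^g(\by)$ as $z=\sum z_V\epsilon_V$, where $V$ runs over the subsets of $\{1,\dots,n\}$ with $g$ elements. It is a cocycle if and only if
\begin{equation}\label{eq:cocycle}
\sum_{i\in U}\pm\, y_i\,z_{U\setminus\{i\}}=0
\qquad\text{for every subset $U$ with $g+1$ elements,}
\end{equation}
with the usual alternating signs. Let $\fs(\by)$ be the ideal generated by $I$ and by the coordinates $z_V$ of all such cocycles. Equivalently, one may use the coordinates of the Koszul cycles of degree $n-g$.
\end{con}

\begin{thm}\label{thm:direct}
In the notation of Construction~\ref{con:koszul}, assume that $y_1,\dots,y_g$ is a regular sequence that generates a reduction $J$ of $I$. The following conditions are equivalent.
\begin{enumerate}
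\item $J:I\subseteq\ov I$.
\item The natural map $\HH_{n-g}(\by)\to\HH_{n-g}(\by;R/\ov I)$ is zero.
\item $(\ba):I\subseteq\ov I$ for every regular sequence $\ba$ of length $g$ in $I$.
\end{enumerate}
\end{thm}

The complex $\K(\by;R/\ov I)$ has zero differential, so condition (2) says that $\fs(\by)\subseteq\ov I$. Before proving the theorem we relate $\fs(\by)$ to the links of $I$. Descriptions of colon ideals by Koszul cycles are known in greater generality; see Bou\c{c}a and Hassanzadeh \cite{BoH}.

\begin{lem}\label{lem:links}
For every regular sequence $\ba$ of length $g$ in $I$ one has $(\ba):I\subseteq\fs(\by)$.
\end{lem}

\begin{proof}
The complex $\K^\bullet(\ba)$ has a single nonzero cohomology module, namely $R/(\ba)$ in degree $g$. Hence $\K^\bullet(\ba,\by)=\K^\bullet(\ba)\otimes_R\K^\bullet(\by)$ maps quasi-isomorphically onto $R/(\ba)\otimes_R\K^{\bullet-g}(\by)$. This gives an isomorphism
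\[
\HH^g(\ba,\by)\cong((\ba):I)/(\ba),
\]
which sends a cocycle to its coordinate on the product of the first $g$ basis elements. It thus suffices to show that every cocycle in $\K^g(\ba,\by)$ has its coordinates in $\fs(\by)$.

As $\ba$ lies in $I$, an automorphism of $R^{g+n}$ carries the vector $(\ba,\by)$ to $(\mathbf 0,\by)$. It induces an isomorphism of complexes $\K^\bullet(\ba,\by)\cong\bigwedge R^g\otimes_R\K^\bullet(\by)$, where the first factor has zero differential. A change of basis does not alter the ideal generated by the coordinates of an element. A cocycle of degree $g$ on the right has as its components cocycles in $\K^p(\by)$ with $p\leq g$. Those with $p=g$ have coordinates in $\fs(\by)$ by definition. Those with $p<g$ are coboundaries, because $I$ has grade $g$, and so their coordinates lie in $I$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:direct}]
Lemma~\ref{lem:links} shows that (2) implies (3), and (1) is a special case of (3). Assume (1), and set $\fb=\ov I=\ov J$ and $G=\{1,\dots,g\}$. Given a cocycle $z\in\K^g(\by)$, we prove that $z_V\in\fb$ by induction on $h=|V\setminus G|$.

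If $h=0$, then $V=G$. Equation \eqref{eq:cocycle} for $U=G\cup\{j\}$ shows that $y_jz_G\in J$ for every $j>g$. Therefore $z_G\in J:I\subseteq\fb$.

Let $h>0$. Choose $i\in G\setminus V$ and set $U=V\cup\{i\}$. For $j\in U\setminus G$ the set $U\setminus\{j\}$ has $h-1$ elements outside $G$, so $y_jz_{U\setminus\{j\}}\in\fb^2$ by induction. Now \eqref{eq:cocycle} and Fact~1 give
\[
\sum_{k\in U\cap G}\pm\, y_k\,z_{U\setminus\{k\}}\ \in\ J\cap\fb^2\ \subseteq\ J\cap\ov{J^2}\ =\ J\fb .
\]
So this sum equals $\sum_{k\in G}y_kb_k$ for some $b_k\in\fb$. The difference of the two expressions is a relation on the regular sequence $y_1,\dots,y_g$, and hence its coefficients lie in $J$. The coefficient of $y_i$ is $\pm z_V-b_i$. Thus $z_V\in\fb$.
\end{proof}

\section{Chains of links}

Theorem~\ref{thm:direct} cannot simply be iterated along a chain of links, since a link of $I$ may have a much smaller integral closure than $I$. We get around this by deforming the given chain to one in which every link is taken by a reduction. Comparing a chain with a more generic one is the method of Huneke and Ulrich \cite{HU1,HU2}; for our purposes one parameter is enough.

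From now on $(R,\m)$ is a Gorenstein local ring with infinite residue field. We first record the standard properties of links; see \cite{PS} and \cite[Section~2]{HU1}.

\begin{lem}\label{lem:standard}
Let $A$ be a Gorenstein local ring and $L$ be a Cohen-Macaulay ideal of height $g$, or the unit ideal. Let $\fa\subseteq L$ be generated by a regular sequence of length $g$, and set $L^*=\fa:L$.
\begin{enumerate}
\item The ideal $L^*$ is Cohen-Macaulay of height $g$, or the unit ideal. One has $L=\fa:L^*$, and $L^*/\fa$ is the canonical module of $A/L$.
\item If $\dim A=g$, then $\lambda(A/L)+\lambda(A/L^*)=\lambda(A/\fa)$.
\item Let $\bz$ be a regular sequence on $A/\fa$, and set $A'=A/(\bz)$. Then $\bz$ is regular on $A/L$ and on $A/L^*$, when these are nonzero, and $L^*A'=\fa A':LA'$.
\end{enumerate}
\end{lem}

\begin{proof}
The ring $B=A/\fa$ is Gorenstein, $A/L$ is a maximal Cohen-Macaulay $B$-module or zero, and $L^*/\fa=\Hom_B(A/L,B)$. On such modules $\Hom_B(-,B)$ is an exact duality, and it commutes with reduction modulo a regular sequence; see \cite[3.3.3 and 3.3.10]{BH}.
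\end{proof}

\begin{con}\label{con:family}
Let $I$ be a proper Cohen-Macaulay ideal of height $g\geq1$. Fix an $R$-regular sequence $\bx$ of length $\dim R-g$ such that $I+(\bx)$ is $\m$-primary, and set $R'=R/(\bx)$. We say that $J$ \emph{lifts a minimal reduction} of $IR'$ if $J$ is generated by $g$ elements of $I$ and $JR'$ is a reduction of $IR'$. Such ideals exist because the residue field is infinite. The generators of $J$ together with $\bx$ form a system of parameters of $R$, so they form a regular sequence.

For $c=0,1$ let $\n_c$ be the maximal ideal $(\m,t-c)$ of $R[t]$, and let $S$ be the localization of $R[t]$ at the complement of $\n_0\cup\n_1$. Then $S$ is a semilocal Gorenstein ring and $S/(t-c)=R$. The prime ideal $\p=\m S$ lies in both maximal ideals. Set
\[
R(t)=S_\p\qquad\text{and}\qquad T=R(t)/(\bx)=R'[t]_{\m R'[t]}.
\]
An ideal $\cI$ of $S$ is a \emph{family} if, for $c=0,1$, the ideal $\cI S_{\n_c}$ is Cohen-Macaulay of height $g$ or the unit ideal, and $t-c$ is a nonzerodivisor on $S/\cI$. The \emph{fiber} $\cI(c)$ is the image of $\cI$ in $S/(t-c)=R$. The \emph{generic fiber} is $\cI R(t)$.
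\end{con}

\begin{thm}\label{thm:chain}
In the notation of Construction~\ref{con:family}, let $J$ lift a minimal reduction of $IR'$ and let $\fb$ be the preimage in $R$ of $\ov{IR'}$. Assume that $J:I\subseteq\fb$. Then every ideal in the linkage class of $I$ is contained in $\fb$.

More precisely, for every chain of links $I=I_0,I_1,\dots,I_m$ there is a chain of links $IS=\cI_0,\cI_1,\dots,\cI_m$ of families with the following properties.
\begin{enumerate}
\item $\cI_j(0)=I_j$, while $\cI_j(1)=I$ for even $j$ and $\cI_j(1)=J:I$ for odd $j$.
\item $\cI_j\subseteq\fb S$.
\item For even $j$, the ideals $\cI_jT$ and $IR'$ have the same colength, the same number of generators, and quotients of the same type.
\end{enumerate}
\end{thm}

\begin{proof}
The first assertion follows from (1) and (2) by setting $t=0$. Since $\fb$ is $\m$-primary, $\fb S$ is $\p$-primary; since $\fb$ contains $\bx$, the ideal $\fb S$ is the preimage of $\fb T$. Moreover $\fb T$ is integrally closed, because integral closure commutes with adjoining a variable and with localization.

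We construct $\cI_j$ by induction on $j$, so that it satisfies (1), (2), and
\begin{itemize}
\item[($*$)] $\cI_jT$ contains a parameter ideal $Q_j$ with $\ov{Q_j}=\fb T$ and $Q_j:\cI_jT\subseteq\fb T$.
\end{itemize}
For $j=0$ take $Q_0=JT$. By Lemma~\ref{lem:standard}(3) and flatness, $JT:IT=(J:I)T$, which lies in $\fb T$.

Suppose that $\cI_{j-1}$ has been constructed. Write $J=(f_1,\dots,f_g)$ and $I_j=(a_1,\dots,a_g):I_{j-1}$. Both $I$ and $J:I$ contain $J$, so there are $u_i,v_i\in\cI_{j-1}$ with $u_i(0)=a_i$ and $v_i(1)=f_i$. Set
\[
\alpha_i=(1-t)u_i+tv_i,\qquad \fA_j=(\alpha_1,\dots,\alpha_g),\qquad \cI_j=\fA_j:\cI_{j-1}.
\]
One has $\alpha_i(0)=a_i$ and $\alpha_i(1)=f_i$. Hence $t-c,\alpha_1,\dots,\alpha_g$ is a regular sequence in $S_{\n_c}$ for $c=0,1$, and it remains so in any order. By Lemma~\ref{lem:standard}, $\cI_j$ is a family and its fibers are those listed in (1).

Next we show that $Q_j=\fA_jT$ is a reduction of $\fb T$. As $t-1$ is a nonzerodivisor on $S/\fb S$, one has
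\[
\alpha_i-f_i\in\fb S\cap(t-1)S=(t-1)\fb S .
\]
Choose $r$ with $\fb^{r+1}R'=J\fb^rR'$. In the local ring $S'=S_{\n_1}/(\bx)$ one then has
\[
\fb^{r+1}S'=\fA_j\fb^rS'+(t-1)\fb^{r+1}S'.
\]
Nakayama's lemma gives $\fb^{r+1}S'=\fA_j\fb^rS'$, and the claim follows because $T$ is a localization of $S'$.

In particular $Q_j$ is a parameter ideal of $T$, and so $\bx$ is regular on $R(t)/\fA_jR(t)$. Lemma~\ref{lem:standard} now yields
\[
\cI_jT=Q_j:\cI_{j-1}T\qquad\text{and}\qquad\cI_{j-1}T=Q_j:\cI_jT .
\]
By ($*$) for $j-1$, the ideal $\cI_{j-1}T$ has integral closure $\fb T$ and satisfies condition (1) of Theorem~\ref{thm:direct} with respect to $Q_{j-1}$. Therefore all its links lie in $\fb T$. The first equality above thus proves (2), and the second proves ($*$). This completes the construction.

It remains to verify (3). For $j\geq1$, the parameter ideal $Q_j$ is a reduction of both $\cI_{j-1}T$ and $\cI_jT$. Its $g$ generators are therefore part of a minimal generating set of each. Lemma~\ref{lem:standard} gives
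\begin{gather*}
\lambda(T/\cI_{j-1}T)+\lambda(T/\cI_jT)=e(\fb T),\\
\mu(\cI_jT)=g+\type(T/\cI_{j-1}T),\qquad
\mu(\cI_{j-1}T)=g+\type(T/\cI_jT).
\end{gather*}
So the three invariants depend only on the parity of $j$. For $j=0$ they are those of $IR'$.
\end{proof}

\begin{cor}\label{cor:test}
In the notation of Construction~\ref{con:family}, set $I_0=I$. As long as $I_j\neq R$, choose any $J_j$ that lifts a minimal reduction of $I_jR'$, and set $I_{j+1}=J_j:I_j$. Write $e_j=e(I_jR')$. There is an index $m<2\lambda(R'/IR')$ such that $e_0>e_1>\dots>e_m>0$ and one of the following holds.
\begin{enumerate}
\item $e_{m+1}=0$. In this case $I_m$ is a complete intersection, and $I$ is licci.
\item $e_{m+1}=e_m$. In this case $I$ is not licci.
\end{enumerate}
\end{cor}

\begin{proof}
As $I_{j+1}$ contains $J_j$, the ideal $I_{j+1}R'$ has finite colength and $e_{j+1}\leq e_j$. Let $m$ be the least index for which $e_{m+1}=0$ or $e_{m+1}=e_m$. In the first case $J_m:I_m=R$, that is, $I_m=J_m$. In the second case Fact~2 gives $I_{m+1}R'\subseteq\ov{I_mR'}$. By Theorem~\ref{thm:chain}, the linkage class of $I_m$, which is that of $I$, then consists of proper ideals.

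Set $\lambda_j=\lambda(R'/I_jR')$. For $j\leq m$, Lemma~\ref{lem:standard} gives
\[
\lambda_j+\lambda_{j+1}=\lambda(R'/J_jR')=e_j .
\]
Hence $\lambda_{j+2}=\lambda_j-(e_j-e_{j+1})<\lambda_j$ for $j<m$. It follows that $1\leq\lambda_{2i}\leq\lambda_0-i$ whenever $2i\leq m$, and so $m<2\lambda_0$.
\end{proof}

\begin{rmk}
Let $\fa\subseteq I$ be a complete intersection of height $g$, and let $\bx$ generate a minimal reduction of the maximal ideal of $R/\fa$. Then $\bx$ is $R$-regular and $\lambda(R'/IR')=\deg(R/I)$. With this choice, Corollary~\ref{cor:test} gives Theorem~B.

Suppose that $R$ is a polynomial ring over a computable infinite field, such as $\mathbb Q$, localized at the origin. Then each step is effective. A suitable $J_j$ is found by running through the $g$-tuples of linear combinations of the generators of $I_j$ and through the integers $r$, until $I_j^{r+1}R'=J_jI_j^rR'$. The number $e_j$ is the colength of $J_jR'$. Thus there is an algorithm that decides whether a Cohen-Macaulay ideal of $R$ is licci, and that produces a chain of links when it is.
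\end{rmk}

\section{Minimal ideals}

We now examine the ideals at which the procedure of Corollary~\ref{cor:test} stops. In this section $\dim R=g\geq1$, so that $\bx$ is empty and $T=R(t)$.

\begin{dfn}
An $\m$-primary ideal $I$ is \emph{minimal} if $J:I\subseteq\ov I$ for some minimal reduction $J$ of $I$.
\end{dfn}

By Theorem~\ref{thm:direct} the choice of $J$ is irrelevant. Applying $J:-$ shows that the condition is equivalent to $J:\ov J\subseteq I$. The minimal ideals with reduction $J$ are therefore the ideals between $J+(J:\ov J)$ and $\ov J$.

\begin{thm}\label{thm:minimal}
For an $\m$-primary ideal $I$ the following conditions are equivalent.
\begin{enumerate}
\item $I$ is minimal.
\item Every ideal in the linkage class of $I$ is contained in $\ov I$.
\item $e(I)\leq e(L)$ for every $L$ in the linkage class of $I$.
\item $\lambda(R/I)\leq\lambda(R/L)$ for every $L$ in the even class of $I$.
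\end{enumerate}
When they hold, one also has $\mu(I)\leq\mu(L)$ and $\type(R/I)\leq\type(R/L)$ for every $L$ in the even class of $I$.
\end{thm}

\begin{proof}
Let $J$ be a minimal reduction of $I$, and set $I^*=J:I$. Theorem~\ref{thm:chain} shows that (1) implies (2), and (2) clearly implies (3). If $I$ is not minimal, then $e(I^*)<e(I)$ by Fact~2; thus (3) implies (1).

Suppose that $I$ is not minimal; we show that (4) fails. If $I^*=R$, then $I$ is a complete intersection and its even class contains $R$. Otherwise let $J^*$ be a minimal reduction of $I^*$. Lemma~\ref{lem:standard}(2) gives
\[
\lambda(R/(J^*:I^*))=e(I^*)-e(I)+\lambda(R/I)<\lambda(R/I).
\]

Finally, suppose that $I$ is minimal and that $L$ is in its even class. Theorem~\ref{thm:chain} provides a family $\cI\subseteq\p$ with $\cI(0)=L$ such that $\cI T$ has the same colength, number of generators and type as $I$. The ring $A=S_{\n_0}/\cI S_{\n_0}$ is Cohen-Macaulay of dimension one, $A/tA=R/L$, and $\p A$ is one of its minimal primes. Summing over all minimal primes $\q$ of $A$, one obtains
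\[
\lambda(R/L)=\sum_\q\lambda(A_\q)\,\lambda\bigl(A/(\q,t)\bigr)\geq\lambda(T/\cI T)=\lambda(R/I).
\]
This proves (4). Since $t$ is regular on $A$, one has $\mu(L)=\mu(\cI S_{\n_0})$ and $\type(R/L)=\type(A)$. Neither number increases upon localizing at $\p$, which gives the last assertion.
\end{proof}

\begin{cor}\label{cor:invariant}
Let $I$ be an $\m$-primary ideal that is not licci. Its linkage class contains minimal ideals, and they all have the same integral closure. This closure is the integral closure of the sum of all ideals in the class, and it equals $\ov{I_m}$ for the ideal $I_m$ of Corollary~\ref{cor:test}.
\end{cor}

\begin{proof}
The ideal $I_m$ is minimal by Fact~2. If $L$ is any minimal ideal in the class, then the sum of the class lies between $L$ and $\ov L$ by Theorem~\ref{thm:minimal}.
\end{proof}

As an illustration, we compute this invariant for powers of arbitrary $\m$-primary ideals. Powers and symbolic powers under additional hypotheses are treated in \cite{PU}.

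\begin{cor}
Assume that $g\geq3$. Let $I$ be an $\m$-primary ideal and $s\geq2$. Every ideal $L$ with $I^s\subseteq L\subseteq\ov{I^s}$ is minimal. In particular $I^s$ is not licci, and two such powers can belong to the same linkage class only if they have the same integral closure.
\end{cor}

\begin{proof}
Let $J=(f_1,\dots,f_g)$ be a minimal reduction of $I$. Then $Q=(f_1^s,\dots,f_g^s)$ is a minimal reduction of $L$. Since the $f_i$ form a regular sequence, colons of ideals generated by monomials in them are computed as for variables. Therefore
\[
Q:L\subseteq Q:J^s=Q+J^{(g-1)(s-1)}\subseteq J^s\subseteq L,
\]
because $(g-1)(s-1)\geq s$. The remaining claims follow from Theorem~\ref{thm:minimal} and Corollary~\ref{cor:invariant}.
\end{proof}

\section{The Lazarsfeld-Rao property}

The double link in the proof of Theorem~\ref{thm:minimal} changes all $g$ elements of the regular sequence. In this section we show that changing one of them suffices, and we return to Cohen-Macaulay ideals of any dimension.

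\begin{dfn}
Let $I$ be a Cohen-Macaulay ideal of height $g$. An ideal $I''$ is obtained from $I$ by an \emph{elementary biliaison} if
\[
I^*=(\fc,f):I\qquad\text{and}\qquad I''=(\fc,h):I^*,
\]
where $\fc$ is generated by $g-1$ elements, and $(\fc,f)\subseteq I$ and $(\fc,h)\subseteq I^*$ are complete intersections of height $g$. In this case $I''/\fc=(h/f)\cdot I/\fc$ as fractional ideals of $R/\fc$.
\end{dfn}

\begin{thm}\label{thm:LR}
Let $I$ be a proper Cohen-Macaulay ideal of height $g\geq1$, and let $L$ be an ideal in its even class.
\begin{enumerate}
\item If $\deg(R/L)<\deg(R/I)$, then an elementary biliaison takes $I$ to an ideal $I''$ with $\deg(R/I'')<\deg(R/I)$.
\item If $\deg(R/I)$ is the least multiplicity in the even class, then $\mu(I)\leq\mu(L)$ and $\type(R/I)\leq\type(R/L)$. Moreover, there is a family $\cI$ with
\[
\cI(0)=L,\qquad\cI(1)=I,\qquad\deg\bigl(R(t)/\cI R(t)\bigr)=\deg(R/I).
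\]
\end{enumerate}
\end{thm}

If $L$ also has the least multiplicity, then the two special fibers and the generic fiber of the family in (2) all have the same multiplicity. So the theorem contains Theorem~C. Repeated use of (1) gives the following description of licci ideals.

\begin{cor}
A licci ideal $I$ is obtained from a complete intersection by fewer than $\deg(R/I)$ elementary biliaisons, each of which raises the multiplicity.
\end{cor}

\begin{proof}
The even class of $I$ contains $R$. By Theorem~\ref{thm:LR}(1), one reaches $R$ from $I$ by at most $\deg(R/I)$ elementary biliaisons that lower the multiplicity. The last proper ideal in this sequence is principal modulo $\fc$, so it is a complete intersection. Now reverse the sequence.
\end{proof}

For the proof of the theorem we use two properties of the mixed multiplicity $e_1=e(J^{[g-1]},M^{[1]})$ of $\m$-primary ideals $J$ and $M$ in a local ring of dimension $g$ with infinite residue field. First, $e_1$ is the multiplicity of the ideal generated by $g-1$ general elements of $J$ and one general element of $M$. Second, one has
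\[
e_1^{\,g}\leq e(J)^{g-1}e(M).
\]
These results are due to Risler and Teissier and to Rees and Sharp; see \cite{RS} and \cite[Chapter~17]{SH}.

\begin{lem}\label{lem:descend}
In the notation of Construction~\ref{con:family}, assume that $IR'$ is not minimal. Then an elementary biliaison takes $I$ to an ideal $I''$ with $\deg(R/I'')<\lambda(R'/IR')$.
\end{lem}

\begin{proof}
We first find an elementary biliaison in $R'$ that lowers the colength of $IR'$. If $IR'=(f_1,\dots,f_g)$ is a parameter ideal, take $\fc=(f_1,\dots,f_{g-1})$, $f=f_g^2$ and $h=f_g$; the result is the unit ideal.

Otherwise, let $J\subseteq R'$ be a minimal reduction of $IR'$ and set $M=J:IR'$. This ideal is proper, and $e(M)<e(J)$ by Fact~2. Hence $e_1<e(J)$. Let $\fc$ be generated by $g-1$ general elements of $J$, and let $h$ be a general element of $M$. Then $J=(\fc,f)$ for some $f$, and $\lambda(R'/(\fc,h))=e_1$. By Lemma~\ref{lem:standard}(2), the ideal $(\fc,h):M$ has colength
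\[
e_1-\lambda(R'/M)=e_1-e(J)+\lambda(R'/IR')<\lambda(R'/IR').
\]

Now lift $f$ and the generators of $\fc$ to elements of $I$. Together with $\bx$ they form a system of parameters of $R$. By Lemma~\ref{lem:standard}(3), the resulting link $I^*$ of $I$ maps onto the first link in $R'$, so $h$ lifts to an element of $I^*$. By the same lemma, the second link $I''$ maps onto the second link in $R'$. Therefore
\[
\deg(R/I'')\leq\lambda(R'/I''R')<\lambda(R'/IR').\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:LR}]
Choose a chain of links of even length $m\geq2$ from $I$ to $L$, by complete intersections $\fa_1,\dots,\fa_m$. Let $\bx$ generate a minimal reduction of the maximal ideal of $R/(\fa_1\cap\dots\cap\fa_m)$. Then $\bx$ is regular on $R$ and on each $R/\fa_j$. By Lemma~\ref{lem:standard}(3), the ideal $LR'$ lies in the even class of $IR'$. Furthermore
\[
\deg(R/I)=\lambda(R'/IR')\qquad\text{and}\qquad\deg(R/L)=\lambda(R'/LR').
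\]

(1) By Theorem~\ref{thm:minimal} the ideal $IR'$ is not minimal, and Lemma~\ref{lem:descend} applies.

(2) By Lemma~\ref{lem:descend} the ideal $IR'$ is minimal. The number of generators and the type are unchanged modulo $\bx$, so the two inequalities follow from Theorem~\ref{thm:minimal}. Let $\cI=\cI_m$ be the family given by Theorem~\ref{thm:chain}. It has the required fibers, and
\[
\deg\bigl(R(t)/\cI R(t)\bigr)\leq\lambda(T/\cI T)=\lambda(R'/IR')=\deg(R/I).
\]

For the opposite inequality, recall that $\cI R(t)$ is obtained from $IR(t)$ by an even number of links, by the complete intersections $\fA_jR(t)$. Choose a sequence $\bz$ in $R$ that generates a minimal reduction of the maximal ideal of $R(t)/\bigcap_j\fA_jR(t)$. This is possible because the condition is open and nonempty, and the residue field of $R$ is infinite. The sequence $\bz$ is $R$-regular, and $\lambda(R/(I,\bz))=\deg(R/I)$. By Lemma~\ref{lem:descend} again, the image of $I$ in $R/(\bz)$ is minimal. The defining inclusion survives a flat extension, so the image of $I$ in $R(t)/(\bz)$ is minimal as well. Lemma~\ref{lem:standard}(3) and Theorem~\ref{thm:minimal} now give
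\[
\deg\bigl(R(t)/\cI R(t)\bigr)=\lambda\bigl(R(t)/(\cI,\bz)\bigr)\geq\lambda\bigl(R(t)/(I,\bz)\bigr)=\deg(R/I).\qedhere
\]
\end{proof}

\begin{rmk}
There is no conflict between Theorem~B and the examples in \cite{HMNU}. A regular sequence of forms of the smallest possible degrees need not generate a reduction of a homogeneous $\m$-primary ideal, and often no homogeneous regular sequence does. Theorem~\ref{thm:direct} depends on linking by a reduction, and this is why our argument does not produce homogeneous links.
\end{rmk}

\begin{thebibliography}{99}

\bibitem{BBM}
E.~Ballico, G.~Bolondi, and J.~Migliore, \emph{The Lazarsfeld-Rao problem for liaison classes of two-codimensional subschemes of $\mathbb P^n$}, Amer. J. Math. \textbf{113} (1991), 117--128.

\bibitem{BM}
G.~Bolondi and J.~Migliore, \emph{The structure of an even liaison class}, Trans. Amer. Math. Soc. \textbf{316} (1989), 1--37.

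\bibitem{BoH}
V.~Bou\c{c}a and S.~H.~Hassanzadeh, \emph{Residual intersections are Koszul-Fitting ideals}, Compos. Math. \textbf{155} (2019), 2150--2179.

\bibitem{BH}
W.~Bruns and J.~Herzog, \emph{Cohen-Macaulay rings}, Cambridge Studies in Advanced Mathematics, vol.~39, Cambridge University Press, 1993.

\bibitem{GNW}
L.~Guerrieri, X.~Ni, and J.~Weyman, \emph{An ADE correspondence for grade three perfect ideals}, arXiv:2407.02380.

\bibitem{Ha}
R.~Hartshorne, \emph{On Rao's theorems and the Lazarsfeld-Rao property}, Ann. Fac. Sci. Toulouse Math. (6) \textbf{12} (2003), 375--393.

\bibitem{He}
J.~Herzog, \emph{Komplexe, Aufl\"osungen und Dualit\"at in der lokalen Algebra}, Habilitationsschrift, Universit\"at Regensburg, 1974.

\bibitem{Hu}
C.~Huneke, \emph{Hilbert functions and symbolic powers}, Michigan Math. J. \textbf{34} (1987), 293--318.

\bibitem{HMNU}
C.~Huneke, J.~Migliore, U.~Nagel, and B.~Ulrich, \emph{Minimal homogeneous liaison and licci ideals}, Contemp. Math. \textbf{448} (2007), 129--139.

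\bibitem{HPU1}
C.~Huneke, C.~Polini, and B.~Ulrich, \emph{On the number of generators of licci ideals}, arXiv:2606.11467.

\bibitem{HPU2}
C.~Huneke, C.~Polini, and B.~Ulrich, \emph{Restrictions on the Betti tables of licci ideals}, arXiv:2608.06019.

\bibitem{HU1}
C.~Huneke and B.~Ulrich, \emph{The structure of linkage}, Ann. of Math. (2) \textbf{126} (1987), 277--334.

\bibitem{HU2}
C.~Huneke and B.~Ulrich, \emph{Algebraic linkage}, Duke Math. J. \textbf{56} (1988), 415--429.

\bibitem{HU3}
C.~Huneke and B.~Ulrich, \emph{Liaison of monomial ideals}, Bull. Lond. Math. Soc. \textbf{39} (2007), 384--392.

\bibitem{It}
S.~Itoh, \emph{Integral closures of ideals generated by regular sequences}, J. Algebra \textbf{117} (1988), 390--401.

\bibitem{LR}
R.~Lazarsfeld and P.~Rao, \emph{Linkage of general curves of large degree}, Algebraic geometry---open problems (Ravello, 1982), Lecture Notes in Math., vol.~997, Springer, 1983, 267--289.

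\bibitem{MP}
M.~Martin-Deschamps and D.~Perrin, \emph{Sur la classification des courbes gauches}, Ast\'erisque \textbf{184--185} (1990).

\bibitem{MN}
J.~Migliore and U.~Nagel, \emph{Liaison and related topics: notes from the Torino workshop-school}, Rend. Sem. Mat. Univ. Politec. Torino \textbf{59} (2001), 59--126.

\bibitem{MRS}
C.~Miller, H.~Rahmati, and J.~Striuli, \emph{Duality for Koszul homology over Gorenstein rings}, arXiv preprint, December 2011.

\bibitem{PS}
C.~Peskine and L.~Szpiro, \emph{Liaison des vari\'et\'es alg\'ebriques. I}, Invent. Math. \textbf{26} (1974), 271--302.

\bibitem{PU}
C.~Polini and B.~Ulrich, \emph{Linkage and reduction numbers}, Math. Ann. \textbf{310} (1998), 631--651.

\bibitem{Re}
D.~Rees, \emph{$\mathfrak a$-transforms of local rings and a theorem on multiplicities of ideals}, Proc. Cambridge Philos. Soc. \textbf{57} (1961), 8--17.

\bibitem{RS}
D.~Rees and R.~Y.~Sharp, \emph{On a theorem of B.~Teissier on multiplicities of ideals in local rings}, J. London Math. Soc. (2) \textbf{18} (1978), 449--463.

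\bibitem{SH}
I.~Swanson and C.~Huneke, \emph{Integral closure of ideals, rings, and modules}, London Math. Soc. Lecture Note Series, vol.~336, Cambridge University Press, 2006.

\end{thebibliography}

\end{document}
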